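\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\title{The smooth linearization problem for semisimple actions}
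\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the linearization problem for smooth actions of semisimple Lie groups
around a fixed point. First, we show that an action is linearizable as soon as each
of its vector fields is linearizable on its own. Second, we determine the
representations $V$ such that every action with linear part $V$ is linearizable.
They are those for which the connected stabilizers of the closed orbits have compact
centre.

Both results rest on a slice theorem for smooth, non-proper actions. Its proof
removes flat error terms by an induction over blow-ups, combined with a contraction
towards the minimal vectors.
\end{abstract}

\section*{Introduction}

Let $\rho$ be a smooth action of a real semisimple Lie algebra $\g$ on a manifold $M$,
and let $x$ be a common zero of the vector fields $\rho(X)$. Their linear parts form
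the \textbf{isotropy representation} $V=T_xM$. The action is called
\textbf{linearizable} at $x$ if there are smooth coordinates centred at $x$ in which
all the $\rho(X)$ are linear. We use the same word for a single vector field.

For compact $\g$, every action is linearizable by Bochner's theorem \cite{Boc}. For
general $\g$, linearizing coordinates exist formally, by Hermann \cite{Her}, and for
analytic actions, by Guillemin--Sternberg \cite{GS} and Kushnirenko \cite{Kus}. The
smooth case is different. Guillemin and Sternberg gave a non-linearizable action of
$\mathfrak{sl}_2(\R)$ on $\R^3$, and Cairns and Ghys \cite{CG} gave non-linearizable
actions of the groups $SL_2(\R)$ on $\R^3$ and $SL_3(\R)$ on $\R^8$. In the positive
direction, the main known result is the theorem of \cite{CG} that actions of
$SL_n(\R)$ on $\R^n$ are linearizable. It is an ingredient of the classification of
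$SL_n(\R)$-actions on closed $n$-manifolds \cite{FiM}. Already for $SL_n(\R)$ in
dimensions above $n$, the lack of a smooth linearization theorem confines the
classification of actions with fixed points to the analytic case \cite{Son}.

Weinstein's linearization problem for Poisson structures \cite{Wei} has a parallel
history; the two are compared in \cite{FM}. There, the compact case is due to Conn
\cite{Conn}, and M\u{a}rcu\c{t} and Zeiser \cite{MZ1,MZ2} proved smooth linearization
for the non-compact Lie algebra $\mathfrak{sl}_2(\CC)$. They separate a formal problem
from a flat one, and they suggest that other local normal form problems be approached
in this way. Here we do so for actions, for all semisimple Lie algebras and all
isotropy representations.

Fix a Cartan decomposition $\g=\kk\oplus\pp$ and a maximal abelian subspace
$\fa\subset\pp$. Our first result decides whether a given action is linearizable:

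\begin{theorem}\label{thm:criterion}
A smooth action $\rho$ of a real semisimple Lie algebra is linearizable at a zero $x$
if and only if the vector field $\rho(X)$ is linearizable at $x$ for every $X$ in
$\fa$ and every $X$ in the centre of $\kk$.
\end{theorem}

The coordinates are allowed to depend on $X$. If $\g$ has real rank one and $\kk$ is
semisimple, as for $\mathfrak{sl}_2(\CC)$, only one vector field has to be tested. Our
second result decides when no test is needed:

\begin{theorem}\label{thm:classification}
Let $G$ be a connected semisimple Lie group with finite centre, and let $V$ be a
finite-dimensional real representation of $G$. The following are equivalent:
\begin{enumerate}[(a)]
\item every smooth action of $G$ is linearizable at each fixed point with isotropy
representation $V$;
\item the same holds with $C^1$ coordinates;
\item for every $v\in V$ whose orbit is closed, the identity component of the
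stabilizer $G_v$ has compact centre.
\end{enumerate}
\end{theorem}

We call such representations \textbf{non-degenerate}. The implication
(c)$\,\Rightarrow\,$(a) also holds for local actions of $G$, and for all actions of
$\g$ if $\kk$ is semisimple. Condition (c) is easy to check in examples:

\begin{corollary}
Up to trivial summands, which play no role, the following hold.
\begin{enumerate}[(1)]
\item Any sum of copies of $\R^n$ and $(\R^n)^*$ is non-degenerate for $SL_n(\R)$, and
any sum of copies of $\R^{2n}$ is non-degenerate for $Sp_{2n}(\R)$.
\item For $SO_0(p,q)$, with $p,q\geq1$ and $p+q\geq 3$, the sum of $m$ copies of
$\R^{p,q}$ is non-degenerate if and only if $m\le p+q-3$.
\item A representation of $SL_2(\R)$ is non-degenerate if and only if its non-trivial
irreducible summands have even dimension.
\item The coadjoint representation of a non-compact $G$ is degenerate.
\end{enumerate}
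\end{corollary}

Item (1) contains the smooth case of the theorem of Cairns and Ghys, and extends it to
isotropy representations such as $\R^n\oplus\R^{m-n}$, for any $m>n$. Item (4) shows
that the main theorem of \cite{MZ1,MZ2} has no analogue for the underlying action.

\medskip

The formal problem is solved by the usual semisimple algebra, together with Stowe's
argument for the stability of fixed points \cite{Sto}. For the flat problem, we take
from \cite{MZ1} the idea of retracting onto a skeleton. Our skeleton is the set of
minimal vectors, the retraction is the gradient flow of the moment map \cite{Ness},
and we use it as in Sternberg's theorem on contractions \cite{Ste}. This removes flat
errors, provided that they vanish near the skeleton. The main new step is to arrange
this by induction. After a blow-up, the problem near the skeleton is one of the same
kind, with smaller stabilizers, much as in Kirwan's desingularization of algebraic
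quotients \cite{Kir}. No Nash--Moser iteration is needed.

The counterexamples for (b)$\,\Rightarrow\,$(c) generalize those of \cite{GS,CG}. In
one borderline case, treated in Appendix \ref{app:index}, their construction uses
Elashvili's classification of generic stabilizers \cite{Ela}. The rest of the paper
uses no classification.

\tableofcontents

\section{A slice theorem}\label{sec:slice}

The induction requires a statement about orbits and not only about fixed points. We
formulate it here, and deduce from it the positive results above.

Throughout, $G$ is connected and semisimple with finite centre, $K\subset G$ is the
maximal compact subgroup with Lie algebra $\kk$, and $B$ is the Killing form. Actions
are left actions, so $[\rho(X),\rho(X')]=-\rho([X,X'])$. A map or a vector field is
\textbf{flat} along a submanifold if it vanishes there to infinite order.

\subsection{Closed orbits}

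A \textbf{pair} $(H,N)$ consists of a closed subgroup $H=L\exp(\qq)$ of $G$, where
$L=H\cap K$ and $\qq=\hh\cap\pp$, and a Euclidean representation $N$ of $H$. We require
that $L$ acts orthogonally, that $\qq$ acts by symmetric operators, and that the image
of $H$ is open in a real algebraic subgroup of $GL(N)$. Every representation $V$ of
$G$ has an inner product for which $(G,V)$ is a pair.

The \textbf{moment map} $\mu:N\to\qq$ and the cone of \textbf{minimal vectors} are
defined by
\[B(\mu(n),X)=\langle Xn,n\rangle\quad (X\in\qq),\qquad \MM:=\mu^{-1}(0).\]
We use the following facts from real invariant theory, due to Richardson--Slodowy
\cite{RS} and Luna \cite{Luna}.
\begin{enumerate}
\item[(F1)] An orbit is closed if and only if it meets $\MM$. The closure of any orbit
meets $\MM$ in exactly one $L$-orbit, and the resulting map $\pi:N\to\MM/L$ is
continuous.
\item[(F2)] For $v\in\MM$, let $N_v:=(\hh v)^\perp$. Then $(H_v,N_v)$ is a pair. There
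is an $H_v$-invariant open neighbourhood $\Omega$ of $0$ in $N_v$ such that
$[h,n]\mapsto h(v+n)$ is an open embedding $H\times_{H_v}\Omega\to N$.
\item[(F3)] There is an $H$-invariant polynomial map $p:N\to\R^m$, with homogeneous
components of positive degree, each of whose fibres meets $\MM$ in finitely many
$L$-orbits.
\end{enumerate}

If the orbit of $n$ is closed, the \textbf{split centre} $\zz(n)$ is the set of
elements $Z$ of the centre of $\hh_n$ for which $\ad Z$ is diagonalizable over $\R$ on
$\g$. For $n\in\MM$ it is the intersection of the centre of $\hh_n$ with $\qq$. Hence
$\zz(n)=0$ if and only if the identity component of $H_n$ has compact centre. We set
\[\ZZ(H,N):=\bigcup_{Hn\ \text{closed}}\zz(n).\]
The elements of $\ZZ(H,N)$ are $H$-conjugate to elements of $\qq$, so they act
diagonalizably on $N$ and on $\g/\hh$.

\subsection{The statement}

A \textbf{$(\g,K)$-manifold} is a manifold $M$ with an action $\rho$ of $\g$ whose
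restriction to $\kk$ integrates to an action of $K$. A point $x\in M$ has
\textbf{type} $(H,N)$ if $\g_x=\hh$, $K_x=L$, and we are given an embedding of
$(\hh,L)$-modules $N\subset T_xM$ complementary to $\rho(\g)_x$.

Consider $L$-equivariant germs $\varphi:(N,0)\to(M,x)$ whose differential at $0$ is
this embedding. The \textbf{defect} of $\varphi$ is
\[e_\varphi(X)(n):=\dif\varphi_n(Xn)-\rho(X)_{\varphi(n)},\qquad X\in\hh.\]
We call $\varphi$ a \textbf{slice} if $e_\varphi=0$, and a \textbf{formal slice} if
$e_\varphi$ is flat along the space of fixed vectors $N_0:=N^H$. We write
$N=N_0\oplus N'$, with $N':=N_0^\perp$; this decomposition is $H$-invariant.

\begin{theorem}\label{thm:slice}
Let $x$ be a point of type $(H,N)$ in a $(\g,K)$-manifold. Assume that $\rho(Z)$ is
linearizable at $x$ for every $Z\in\ZZ(H,N)$. Then there is a slice at $x$, and a
neighbourhood of $Kx$ is isomorphic, as a $(\g,K)$-manifold, to a neighbourhood of
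$K[1,0]$ in $G\times_HN$.
\end{theorem}

A fixed point has type $(G,V)$, and a slice at it is a linearization.

\begin{proof}[Proof: Theorem \ref{thm:slice} $\implies$ Theorem
\ref{thm:classification}, (c)$\,\Rightarrow\,$(a)]
Condition (c) says that $\ZZ(G,V)=\{0\}$, so the hypothesis is automatically satisfied.
\end{proof}

\begin{proof}[Proof: Theorem \ref{thm:slice} $\implies$ Theorem \ref{thm:criterion}]
The condition is clearly necessary. For the converse, note that the simply connected
group $\widetilde G$ of $\g$ acts by germs of diffeomorphisms at $x$. Let $\Gamma$
consist of the central elements of $\widetilde G$ which act trivially on $V$ and have
the form $\exp X$, with $X$ in the centre of $\kk$. This subgroup has finite index in
the centre of $\widetilde G$. If $\exp X\in\Gamma$ is such an element, then the
time-one flow of $\rho(X)$ is conjugate to that of its linear part, so it is the
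identity. Thus $G:=\widetilde G/\Gamma$ acts by germs, the compact group $K$ acts on a
neighbourhood of $x$, and this neighbourhood is a $(\g,K)$-manifold. Every
$Z\in\ZZ(G,V)$ is $G$-conjugate to an element of $\fa$, so $\rho(Z)$ is linearizable
at $x$, and Theorem \ref{thm:slice} applies.
\end{proof}

\section{The sketch of the induction}\label{sec:sketch}

We outline the proof of Theorem \ref{thm:slice}. A formal slice exists because the
split centre is the only part of $\hh$ whose representations can be deformed, and the
hypothesis controls this part. It remains to remove a flat defect.

Write the points of $N$ as $n=n_0+r\omega$, with $\omega$ in the unit sphere $\Sph$ of
$N'$. The flow of $\dot n=-\mu(\omega)n$ stays in the orbits of $H$, and it decreases
$r$ exponentially as long as $\mu(\omega)$ stays away from zero. A flat defect then
decays faster than any exponential, and can be integrated along the flow. This gives a
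slice if the defect is zero for all $\omega$ close to $\MM\cap\Sph$
(Section \ref{sec:contraction}).

To achieve the latter, we regard $(n_0,\omega,r)$ as coordinates on a blow-up. A point
$(0,\omega,0)$ with $\omega\in\MM\cap\Sph$ has type $(H_\omega,N_\omega)$, and
$H_\omega\neq H$. By induction it has a slice, which shows that near this point the
action is a product in the direction normal to $\{r=0\}$. A product structure is the
same as an invariant transverse vector field, and such vector fields can be glued with
an invariant partition of unity (Section \ref{sec:proof}).

\section{Prerequisites}\label{sec:pre}

\subsection{Invariant functions and slice representations}

\begin{lemma}\label{lem:git}
Let $(H,N)$ be a pair and let $v\in\MM$.
\begin{enumerate}[(a)]
\item There is an $H$-invariant homogeneous polynomial $P$ on $N$, of some degree
$d>0$, which is positive on $\MM\setminus\{0\}$.
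\item For every $L$-invariant neighbourhood $O$ of $v$ in $\MM$, there is an
$H$-invariant smooth function $f:N\to[0,1]$, with $f(v)=1$ and with support in
$\pi^{-1}(O/L)$.
\item If $n\in N_v$ has a closed $H_v$-orbit then, for small $t>0$, the vector $v+tn$
has a closed $H$-orbit and stabilizer $(H_v)_n$. In particular,
$\ZZ(H_v,N_v)\subset\ZZ(H,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F3), the cone $p^{-1}(0)\cap\MM$ is $\{0\}$. So a sum of suitable even powers of
the components of $p$ satisfies (a).

For (b), shrink $O$ so that it is open, and $\overline O$ is compact and meets the
fibre of $p$ through $v$ only in $Lv$. Choose a bump function $\kappa$ at $p(v)$ which
vanishes near $p(\partial O)$. Set $f=\kappa\circ p$ on $\pi^{-1}(O/L)$ and $f=0$
elsewhere. As $p$ factors through $\pi$, this function is smooth.

For (c), let $U:=H(v+\Omega)$. By (F2), for small $t$ the vector $v+tn$ has the stated
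stabilizer and its orbit is closed in $U$. The set $\pi^{-1}((U\cap\MM)/L)$ is a
neighbourhood of $v$ which contains the orbit closures of its points. It lies in $U$,
because $U$ is open and invariant. So the orbit is closed in $N$.
\end{proof}

\subsection{Formal slices}

\begin{lemma}\label{lem:straight}
Let $\xi$ be a vector field which is linearizable at a zero $x$, with diagonalizable
linear part, and which is tangent to a submanifold $Q$ through $x$. Then there are
coordinates $(a,b)$ in which $Q=\{b=0\}$ and $\xi(a,b)=(A_1a,A_2b)$, with $A_1,A_2$
linear.
\end{lemma}

\begin{proof}
In linearizing coordinates, choose an invariant complement to $T_xQ$. Then $\xi$ has
the stated form, and $Q$ is a graph $b=f(a)$. Tangency means that
$\dif f_a(A_1a)=A_2f(a)$. So $\xi$ keeps its form if we replace $b$ by $b-f(a)$.
\end{proof}

In the rest of this subsection, $x$ satisfies the hypothesis of Theorem
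\ref{thm:slice}. Let $\fs:=[\hh,\hh]$, let $\fl$ be the Lie algebra of $L$, and let
$Z_1,\dots,Z_l$ be a basis of $\zz:=\zz(0)$. Then $\fs$ is semisimple or zero, and
$\hh=\fs+\zz+\fl$.

\begin{lemma}\label{lem:fixed}
Near $x$, the set $F$ of points fixed by $\hh$ and $L$ is a submanifold, and $T_xF$ is
the space of $(\hh,L)$-invariants in $T_xM$.
\end{lemma}

\begin{proof}
The zeros of $\rho(Z_1)$ form a submanifold tangent to $\ker Z_1$. The other fields
$\rho(Z_i)$ are tangent to it, and their restrictions are linearizable by Lemma
\ref{lem:straight}. Repeating this, we see that the zeros of $\zz$ form an
$(\hh,L)$-invariant submanifold with tangent space $T:=(T_xM)^{\zz}$. Identify it with
a neighbourhood of $0$ in $T$.

For $\fs$ we follow \cite{Sto}. Define $c(y)\in\Hom(\fs,T)$ by $c(y)(X)=\rho(X)_y$.
The bracket relations say that $\delta_yc(y)=0$, where
\[(\delta_yc)(X,X'):=D\rho(X)_y\,c(X')-D\rho(X')_y\,c(X)-c([X,X']).\]
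Now $\delta_0$ is the Chevalley--Eilenberg differential, and $Dc_0$ has kernel
$T^{\fs}$ and image the coboundaries. By Whitehead's lemma, this image is
$\ker\delta_0$. Write $\Hom(\fs,T)=\ker\delta_0\oplus C$. The first component of $c$ is
a submersion at $0$. For small $y$ the map $\delta_y$ is injective on $C$, so $c(y)$
vanishes as soon as its first component does. Hence the zeros of $\fs+\zz$ form a
submanifold tangent to $T^{\fs}$. Finally, apply Bochner's theorem to the action of
$L$ on it.
\end{proof}

\begin{proposition}\label{prop:formal}
There is a formal slice at $x$.
\end{proposition}

\begin{proof}
Take $F$ small and connected. For $y\in F$, let $J^k_y$ be the space of $k$-jets at
$y$ of functions vanishing at $y$. These spaces form a vector bundle $J^k\to F$ of
$(\hh,L)$-modules. A linear vector field is preserved by translations along its
kernel. Therefore each $Z_i$ acts diagonalizably on $J^k_y$, with eigenvalues
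independent of $y$. The same holds for the Casimir element of $\fs$, since its
eigenvalues on finite-dimensional modules form a discrete set.

These properties pass to the bundles $\Hom(J^k,J^{k'})$ and $\Hom(T_xM,TM|_F)$. On
these bundles, project spectrally onto the kernels of the $Z_i$ and of the Casimir
element, and then average over $L$. We obtain a smooth projection $\Pi$ onto the
invariants, which commutes with equivariant linear maps.

Applying $\Pi$ to any smooth splittings of the surjections $J^{k+1}\to J^k$, we obtain
equivariant smooth splittings. Their compositions lift $T_y^*M=J^1_y$ to formal
coordinates at $y$. So we get equivariant formal diffeomorphisms
$E_y:(T_yM,0)\to(M,y)$, tangent to the identity, whose Taylor coefficients are smooth
in $y\in F$. Applying $\Pi$ to a trivialization of $TM|_F$, we get for $y$ near $x$
equivariant isomorphisms $\theta_y:T_xM\to T_yM$, with $\theta_x$ the identity.

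Since $N_0\subset T_xF$, there is a map $\iota:(N_0,0)\to(F,x)$ tangent to the
inclusion. By Borel's lemma, there is a smooth map $\varphi(n_0+n')$ whose Taylor
series in $n'\in N'$ is $E_{\iota(n_0)}(\theta_{\iota(n_0)}n')$, for all small $n_0$.
Its defect is flat along $N_0$. Averaging over $L$, in coordinates on $M$ in which $L$
acts linearly, makes $\varphi$ equivariant and does not change these series.
\end{proof}

\subsection{Tubes}

Let $Y:=G\times_HN$ and $Y_0:=G\times_HN_0$. Denote the action of $\g$ on $Y$ by
$\rho_0$, and identify $N$ with the fibre $\{[1,n]\}$.

\begin{lemma}\label{lem:tube}
A formal slice $\varphi$ extends to a $K$-equivariant diffeomorphism $\Theta$, from a
neighbourhood of $K[1,0]$ in $Y$ onto a neighbourhood of $Kx$, such that
$\Theta^*\rho-\rho_0$ is flat along $Y_0$. If $\varphi$ is a slice, then
$\Theta^*\rho=\rho_0$.
\end{lemma}

\begin{proof}
Let $\qq^\perp\subset\pp$ and $\fl^\perp\subset\kk$ be the orthogonal complements.
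Write $g\cdot y$ for the action of $K$ and for the local action of $G$ on $M$. The map
$K\times_L(\qq^\perp\times N)\to Y$ sending $[k,U,n]$ to $[k\exp U,n]$ is a
diffeomorphism near the zero section. Hence we can define
\[\Theta[k\exp U,n]:=k\cdot(\exp U\cdot\varphi(n)).\]
This map is injective on $K[1,0]$ and is a local diffeomorphism there. So it is a
diffeomorphism on a neighbourhood.

For $h=\exp X\in H$ close to $1$, the maps $n\mapsto\varphi(hn)$ and
$n\mapsto h\cdot\varphi(n)$ agree to infinite order along $N_0$. Indeed, the
$t$-derivative of $\exp(-tX)\cdot\varphi(\exp(tX)n)$ is the image of
$e_\varphi(X)(\exp(tX)n)$ under the flow. Let
$\mathcal{S}:=\exp(\fl^\perp)\exp(\qq^\perp)$; near $1$, this is a transversal to $H$.
For $g\in G$ and $s\in\mathcal S$ close to $1$, write $gs=s'h$, with $s'\in\mathcal S$
and $h\in H$. Then
\[\Theta(g[s,n])=s'\cdot\varphi(hn),\qquad g\cdot\Theta[s,n]=s'\cdot h\cdot\varphi(n).\]
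The two sides agree to infinite order along $n\in N_0$, and they are equal if
$e_\varphi=0$. Differentiating in $g$ gives the statement near $[1,0]$, and
$K$-equivariance gives it near $K[1,0]$.
\end{proof}

\section{The contraction}\label{sec:contraction}

Assume that $N'\neq0$. We use polar coordinates $n=n_0+r\omega$, with
$\omega\in\Sph$ and $r\ge0$. A smooth function of $(n_0,\omega,r)$ which is flat along
$r=0$ is the same as a smooth function on $N$ which is flat along $N_0$. Set
\[\sigma(n):=\mu(\omega)\in\qq.\]

\begin{proposition}\label{prop:contraction}
Let $\varphi$ be a formal slice whose defect vanishes wherever $|\sigma|\le\eps$, for
some $\eps>0$. Then there is a slice $\Phi$ which agrees with $\varphi$ to infinite
order along $N_0$.
\end{proposition}

\begin{proof}
\underline{The flow.} Let $n(s)$ be the flow of $\dot n=-\sigma(n)n$. Since
$\langle\sigma\omega,\omega\rangle=|\sigma|^2$, it is given by
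\[\dot n_0=0,\qquad \dot r=-|\sigma|^2r,\qquad
\dot\omega=-\sigma\omega+|\sigma|^2\omega.\]
Moreover,
$\frac{\dif}{\dif s}|\sigma|^2=4\langle\sigma\omega,\dot\omega\rangle=-4|\dot\omega|^2\le0$.
Therefore the compact sets $Q_\delta:=\{|n_0|\le\delta,\ r\le\delta\}$ and the set
$\{|\sigma|\le\eps\}$ are preserved for $s\geq0$, and for $T\geq 0$ we have
\begin{equation}\label{eq:decay}
|\sigma(n(T))|\ge\eps\quad\implies\quad r(T)\le e^{-\eps^2T}\,r(0).
\end{equation}

\underline{The construction of $\Phi$.} Identify a neighbourhood of $x$ with a vector
space on which $L$ acts linearly. Multiply the fields $\rho(X)$ by an $L$-invariant,
compactly supported function which equals $1$ near $x$. Let $\Lambda_s$ be the flow of
\[\dot n=-\sigma(n)n,\qquad \dot y=-\rho(\sigma(n))_y.\]
For small $\delta$ and $T\geq0$, define $\Phi_T$ on $Q_\delta$ by
\[\big(n,\Phi_T(n)\big)=\Lambda_{-T}\big(n(T),\varphi(n(T))\big).\]
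Then $\Phi_0=\varphi$. With $\mathcal E(n):=e_\varphi(\sigma(n))(n)$, we have
\[\partial_T\Phi_T(n)=-\big(D_y\Lambda_{-T}\big)_{(n(T),\varphi(n(T)))}\ \mathcal E(n(T)).\]
We estimate this in polar coordinates. The $(\omega,y)$-components of $\Lambda_s$ form
the flow of a compactly supported vector field, and $n(T)$ stays in $Q_\delta$. By
Gronwall's inequality, their derivatives of any fixed order grow at most exponentially
in time. The derivatives of $\mathcal E$ are $O(r^m)$ for every $m$, and they vanish
where $|\sigma|<\eps$. So the chain rule and \eqref{eq:decay} give, for all $k,m$,
\[|D^k\partial_T\Phi_T(n)|\le C_{k,m}\,r^m\,e^{(c_k-m\eps^2)T},\]
where $c_k$ does not depend on $m$. For large $m$ this is integrable in $T$. Thus
$\Phi_T$ converges with all derivatives to a map $\Phi$, and $\Phi-\varphi$ is flat
along $r=0$. The construction is $L$-equivariant, so $\Phi$ is a formal slice. Also,
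$\Phi=\varphi$ wherever $|\sigma|\le\eps$.

Shrink $\delta$ so that the cut-off function is $1$ near $\Phi(Q_\delta)$, and write
$e:=e_\Phi$. Passing to the limit in
$\Lambda_s(n,\Phi_{T+s}(n))=(n(s),\Phi_T(n(s)))$, we see that $\Lambda_s$ preserves
the graph of $\Phi$ for $s\geq0$. This means that
\begin{equation}\label{eq:onedirection}
e(\sigma(n))(n)=0.
\end{equation}

\underline{The defect vanishes.} Let $\partial_X$ be the derivative along
$n\mapsto Xn$. Since $e(X)=\partial_X\Phi-\rho(X)\circ\Phi$, the bracket relations give
\[\partial_Xe(X')-\partial_{X'}e(X)=D\rho(X)\,e(X')-D\rho(X')\,e(X)-e([X,X']).\]
At a point $n\notin N_0$, take $X=\sigma(n)$. Differentiating \eqref{eq:onedirection}
shows that $\partial_{X'}e(X)=-e(\partial_{X'}\sigma)$ at $n$. Hence, at this point,
\[\partial_{X}e(X')=D\rho(\sigma)\,e(X')-e([\sigma,X'])-e(\partial_{X'}\sigma).\]
The functions $\sigma$ and $\partial_{X'}\sigma$ depend only on $\omega$, so they are
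bounded. Therefore $|\frac{\dif}{\dif s}e(n(s))|\le C|e(n(s))|$, and
\[|e(n)|\le \exp(CT)\,|e(n(T))|\qquad\text{for all } T\ge0.\]
If $|\sigma(n(T))|<\eps$ for some $T$, the right-hand side is zero. Otherwise, it tends
to zero by \eqref{eq:decay}, because $e$ is flat along $N_0$. So $e=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:slice}}\label{sec:proof}

By Lemma \ref{lem:tube}, it suffices to construct a slice. We use induction on the
dimension of $H$ and then on its number of components. If $N'=0$, a formal slice is a
slice, and Proposition \ref{prop:formal} applies. So let $N'\neq0$. By Proposition
\ref{prop:formal} and Lemma \ref{lem:tube}, we may assume that $M$ is a $K$-invariant
neighbourhood of $x=[1,0]$ in $Y$, and that $\rho-\rho_0$ is flat along $Y_0$.

\subsection{The blow-up}

The group $H$ acts on $\widetilde N:=N_0\times\Sph\times\R$ by
\[h(n_0,\omega,r)=\Big(n_0,\ \frac{h\omega}{|h\omega|},\ |h\omega|\,r\Big),\]
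and the map $(n_0,\omega,r)\mapsto n_0+r\omega$ is equivariant. It induces
\[\beta:\widetilde Y:=G\times_H\widetilde N\longrightarrow Y,\]
which is a local diffeomorphism outside the hypersurface $D:=\{r=0\}$. A vector field
which is flat along $Y_0$ lifts to a smooth vector field which is flat along $D$. So
$\rho$ and $\rho_0$ lift to actions $\tilde\rho$ and $\tilde\rho_0$ on
$\widetilde M:=\beta^{-1}(M)$. They have the same underlying $K$-action, they are
tangent to $D$, and their difference is flat along $D$.

For $\omega\in\MM\cap\Sph$, let $x_\omega:=[1,(0,\omega,0)]$. The \textbf{skeleton} is
the compact set
\[\Sigma:=\bigcup_{\omega\in\MM\cap\Sph}Kx_\omega\subset D.\]

\begin{lemma}\label{lem:transverse}
Near each orbit $Kx_\omega$ there is a $(\tilde\rho,K)$-invariant vector field
transverse to $D$.
\end{lemma}

\begin{proof}
An element of $H$ which preserves the ray through $\omega$ fixes $\omega$, by Lemma
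\ref{lem:git}(a). So the stabilizer of $x_\omega$ in $G$ is $H_\omega$. Sending
$\partial_r$ to $\omega$ identifies the $H_\omega$-modules $T_{(0,\omega,0)}\widetilde N$
and $N$. As $\hh\omega\perp\omega$, the tangent space of the $H$-orbit corresponds to
$\hh\omega$. Thus $x_\omega$ has type $(H_\omega,N_\omega)$ for $\tilde\rho_0$, hence
also for $\tilde\rho$. The subspace $N_\omega$ contains the $H_\omega$-fixed vector
$\partial_r$.

We check the hypothesis of Theorem \ref{thm:slice} at $x_\omega$. Let
$Z\in\ZZ(H_\omega,N_\omega)$. By Lemma \ref{lem:git}(c), $\rho(Z)$ is linearizable at
$x$. It is tangent to $Y_0$, so Lemma \ref{lem:straight} gives coordinates with
$Y_0=\{b=0\}$ and $\rho(Z)=(A_1a,A_2b)$. The normal space of $Y_0$ at $x$ is $N'$, and
$Z\omega=0$. So $\omega$ corresponds to a vector $b_0\neq0$ with $A_2b_0=0$. Let $b'$
range over an $A_2$-invariant complement of $\R b_0$. Changes of coordinates which
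preserve $Y_0$ lift smoothly to the blow-up. So $\widetilde M$ has coordinates
$(a,t,b')$, centred at $x_\omega$, in which
\[\beta(a,t,b')=\big(a,\,t(b_0+b')\big).\]
In these coordinates $\tilde\rho(Z)=(A_1a,0,A_2b')$, which is linear.

Since $\omega\notin N_0$, we have $H_\omega\neq H$. By induction, there is a slice at
$x_\omega$, and Lemma \ref{lem:tube} identifies $(\widetilde M,\tilde\rho)$ near
$Kx_\omega$ with an open set in $G\times_{H_\omega}N_\omega$. The constant vector field
$\partial_r$ on $N_\omega$ induces an invariant vector field on this model. It is
transverse to $D$ along $Kx_\omega$, hence also nearby.
\end{proof}

\subsection{Linearization near the skeleton}

Let $P$ be as in Lemma \ref{lem:git}(a). On the open set $\{P(\omega)>0\}$, which
contains $\Sigma$, the function $t:=rP(\omega)^{1/d}$ is invariant. Using it in place
of $r$, we obtain a $G$-invariant vector field $W_0:=\partial_t$, transverse to $D$.

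\begin{lemma}\label{lem:glue}
Near $\Sigma$ there is a $(\tilde\rho,K)$-invariant vector field $W$ such that $W-W_0$
is flat along $D$.
\end{lemma}

\begin{proof}
We first work near one orbit $Kx_\omega$. The flow of the vector field from Lemma
\ref{lem:transverse} identifies a neighbourhood $U$ of this orbit with a product
$(U\cap D)\times(-\delta,\delta)$, on which $\tilde\rho$ and $K$ act only through the
first factor. Let $u$ be the second coordinate, and let $\sum_ku^kw_k$ be the Taylor
series of $W_0$, where the vector fields $w_k$ do not depend on $u$. The field $W_0$ is
$K$-invariant, and $[\tilde\rho(X),W_0]$ is flat along $D$. So every $w_k$ is
$(\tilde\rho,K)$-invariant. Let $\kappa$ be a bump function equal to $1$ near $0$.
After shrinking $U$ once, Borel's series
\[W_\omega:=\sum_{k\ge0}\kappa(u/\eps_k)\,u^kw_k\]
converges with all derivatives if $\eps_k\to0$ fast enough. It is invariant, and
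$W_\omega-W_0$ is flat along $D$.

Next we construct invariant cut-off functions. Let $U'$ be a $K$-invariant open
neighbourhood of $Kx_\omega$ with compact closure in $U$. Apply Lemma \ref{lem:git}(b)
to the vector $\omega/P(\omega)^{1/d}$, and define a $G$-invariant function on
$D\cap\{P>0\}$ by
\[\chi[g,(n_0,\omega',0)]:=f\big(\omega'/P(\omega')^{1/d}\big).\]
It equals $1$ on $Kx_\omega$. If $O$ is small, its support meets $\Sigma$ only inside
$U'$. Extend $\chi|_{U\cap D}$ to $U$, independently of $u$. The extension is
$(\tilde\rho,K)$-invariant, and its support meets $\partial U'$ in a compact set
disjoint from $\Sigma$. Restrict it to $U'$ and extend by zero. We obtain a function
$\chi_\omega\geq0$ which is smooth and invariant outside this compact set, hence near
$\Sigma$.

Choose finitely many $\omega_i$ such that $\sum_i\chi_{\omega_i}>0$ on $\Sigma$, and set
\[W:=\Big(\sum_i\chi_{\omega_i}W_{\omega_i}\Big)\Big/\sum_i\chi_{\omega_i}.\qedhere\]
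\end{proof}

\subsection{The end of the proof}

For $y\in D$ near $\Sigma$ and small $s$, let $\Psi$ send the time-$s$ flow of $W_0$
through $y$ to the time-$s$ flow of $W$ through $y$. Then $\Psi$ is a $K$-equivariant
diffeomorphism near $\Sigma$, and it agrees with the identity to infinite order along
$D$. It carries $\tilde\rho_0$ to $\tilde\rho$, because these actions coincide on $D$
and commute with the respective flows.

Let $\psi:=\beta\circ\Psi|_{\widetilde N}$. By compactness, for some $\eps>0$ this map
is defined wherever $|\mu(\omega)|<3\eps$ and $n_0,r$ are small. It is
$(\hh,L)$-equivariant as a map to $(M,\rho)$, and it agrees with $\beta$ to infinite
order along $r=0$. Let $\kappa$ be a smooth function which equals $1$ on $[0,2\eps]$
and has support in $(-3\eps,3\eps)$. In coordinates at $x$ in which $L$ acts linearly,
define
\[\varphi:=\beta+\kappa(|\mu(\omega)|)\,(\psi-\beta)\qquad\text{for } r\ge0.\]
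The second term is flat along $r=0$. So $\varphi$ descends to a smooth map on $N$,
which agrees with the inclusion $N\subset Y$ to infinite order along $N_0$. Thus
$\varphi$ is a formal slice, and its defect vanishes wherever $|\sigma|\le\eps$. (If
$\Sigma$ is empty, this holds for the inclusion itself and small $\eps$.) Proposition
\ref{prop:contraction} now gives a slice, and Theorem \ref{thm:slice} is proved.\qed

\section{Non-linearizable actions}\label{sec:counter}

Since (a)$\,\Rightarrow\,$(b) is trivial, Theorem \ref{thm:classification} will follow
once we construct a counterexample whenever (c) fails. For a minimal vector $v\in V$,
write
\[H:=G_v=L\exp(\qq),\qquad N:=N_v,\qquad \zz:=\zz(v).\]
Note that $v\in N^H$, and that $v\neq0$ if $\zz\neq0$. The \textbf{centroid} of $\g$
is the algebra of linear maps $\tau:\g\to\g$ which commute with $\Ad(G)$. For such a
map, $\tau\zz$ is abelian and commutes with $\hh$. The following lemma is proved in
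Appendix \ref{app:index}.

\begin{lemma}\label{lem:alternative}
If (c) fails, there is a minimal vector $v$ for which one of the following holds:
\begin{enumerate}[(i)]
\item $\tau Z\notin\hh$, for some $Z\in\zz$ and some $\tau$ in the centroid;
\item $\tau Z\in\hh$ acts non-trivially on $N$, for some such $Z$ and $\tau$;
\item there are $Z\in\zz$ and an $H$-invariant linear form $\lambda$ on $\zz$ with
$\lambda(Z)\ne0$.
\end{enumerate}
\end{lemma}

We fix such $v$ and $Z$, and $\tau$ or $\lambda$.

\subsection{A deformation inside one tube}

Let $\g_\alpha$ be the weight spaces of $\zz$ in $\g$, and let $\alpha^\sharp\in\zz$ be
$B$-dual to $\alpha$. Fix a $K$-invariant inner product on $\g$ and unit vectors
$\nu_\alpha\in\wedge^{\mathrm{top}}\g_\alpha$. Define
\[b:G\to\zz,\qquad b(g):=\sum_\alpha\log|\Ad(g)\nu_\alpha|\ \alpha^\sharp.\]
For $k\in K$, $l\in L$ and $U$ in the centralizer $\g_0$ of $\zz$, we have
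\[b(kgl)=\Ad(l)^{-1}b(g),\qquad
b(g\exp U)=b(g)+\sum_\alpha\tr(\ad U|_{\g_\alpha})\,\alpha^\sharp.\]
For $U\in\zz$, the last sum equals $U$. Let $X^R$ be the right-invariant vector field
of $X\in\g$, and let $b_X:=X^R(b)$. Then $b_X$ is invariant under right translation by
$\exp(\g_0)$. Since $\qq\subset\g_0$, we obtain
\begin{equation}\label{eq:b}
b_X(gh^{-1})=\Ad(h)\,b_X(g)\ \ (h\in H),\qquad b_X=0\ \ (X\in\kk),\qquad b_Z(1)=Z.
\end{equation}

By (F2), regard $G\times_H\Omega$ as an open subset of $V$. By Lemma \ref{lem:git},
normalize $P$ so that $P(v)=1$, and choose a $G$-invariant function $f:V\to[0,1]$ with
$f(v)=1$, whose support lies in $G\times_H\Omega$ and in $\{\frac12<P<2\}$. For
$U\in\zz$, define a vector field $\xi(U)$ on $G\times\Omega$ by
\[\xi(U)_{(g,n)}:=\begin{cases}
f(v+n)\,\big((\tau U)^{\mathrm{left}}_g,\,0\big)&\text{in cases (i) and (ii)},\\[2pt]
f(v+n)\,\lambda(U)\,(0,\,v)&\text{in case (iii)},
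\end{cases}\]
where $(\tau U)^{\mathrm{left}}$ is the left-invariant vector field. The fields
$\xi(U)$ commute with each other and with the $X^R$, and they annihilate the functions
$b_X$. Therefore, for every $\eps\in\R$,
\[X\longmapsto X^R+\eps\,\xi(b_X)\]
is an action of $\g$ on $G\times\Omega$. The map $(g,n)\mapsto(gh^{-1},hn)$ sends
$\xi(U)$ to $\xi(\Ad(h)U)$. So, by \eqref{eq:b}, $\xi(b_X)$ descends to
$G\times_H\Omega$. Extending it by zero, we obtain a smooth vector field $c(X)$ on $V$.
If $\rho_0$ is the linear action, then $\rho_0+\eps c$ is an action of $\g$ on $V$,
and it agrees with $\rho_0$ on $\kk$.

Its vector fields are complete and preserve the set $\{f\neq0\}$. Indeed, the fields
$\xi(U)$ are complete, and the flow at time $t$ on $G\times\Omega$ sends $(g,n)$ to the
image of $(\exp(tX)g,n)$ under the time-one flow of $\eps\,\xi\big(b(\exp(tX)g)-b(g)\big)$.

\subsection{Proof of Theorem \ref{thm:classification}, (b) implies (c)}

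Let $t_j:=5^{-j}$, and let $c_j$ be the push-forward of $c$ under multiplication by
$t_j$. The $c_j$ vanish near $0$, and their supports lie in disjoint $G$-invariant
sets. If $\eps_j>0$ tends to zero fast enough, then
\[\rho:=\rho_0+\sum_{j\geq0}\eps_jc_j\]
converges with all derivatives on compact sets. It is an action by complete vector
fields, $\rho-\rho_0$ is flat at $0$, and $\rho=\rho_0$ on $\kk$. Hence $\rho$
integrates to a smooth action of $G$ on $V$, with isotropy representation $V$ at the
origin.

Assume that $\rho(Z)$ is $C^1$-linearizable at $0$. Then, near $0$, its zeros form a
$C^1$ submanifold tangent to $\ker Z$, and at each zero its linear part has the same
eigenvalues as $Z$ on $V$.

In cases (i) and (iii), $c(Z)_v$ equals $(\tau Z)v$ or $\lambda(Z)v$, which is a
non-zero vector in $\ker Z$. Decompose $V=\ker Z\oplus\operatorname{im}Z$. The first
component of $\rho_0(Z)$ is zero, and that of $c(Z)$ is nowhere zero on a neighbourhood
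$O$ of $v$. So $\rho(Z)$ has no zero in any of the sets $t_jO$. But a $C^1$ submanifold
tangent to $\ker Z\ni v$ meets $t_jO$ for large $j$. This is a contradiction.

In case (ii), the field $\rho_0(Z)+\eps c(Z)$ is tangent to $v+\Omega$, where it equals
$n\mapsto(Z+\eps f(v+n)\,\tau Z)n$. So $t_jv$ is a zero of $\rho(Z)$, and the
eigenvalues of $(Z+\eps_j\tau Z)|_N$ are among those of the linear part there. The
element $\tau Z$ is central in $\hh$. So it acts on $N$ by a non-zero normal operator,
which commutes with $Z$. Hence one of these eigenvalues is $a+\eps_ja'$, with $a$ and
$a'\neq0$ independent of $j$. For large $j$ this is not an eigenvalue of $Z$ on $V$,
which is again a contradiction.\qed

\subsection{Proof of the Corollary}

Trivial summands do not change the stabilizers of closed orbits. For a minimal vector
$v$, the algebra $\g_v$ is closed under transposition.

(1) For $SL_n(\R)$, identify covectors with vectors, and let $U\subset\R^n$ be the span
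of the components of $v$. Then $\g_v=\mathfrak{sl}(U^\perp)$. For $Sp_{2n}(\R)$, we
obtain $\g_v=\mathfrak{sp}((U+JU)^\perp)$, where $J$ is the matrix of the invariant
form. These algebras have no centre.

(2) In the same way, $\g_v=\mathfrak{so}((U+JU)^\perp)$. The annihilator of $U$ in
$\mathfrak{so}(p,q)$ has dimension $\binom{p+q-\dim U}{2}$. If $m\le p+q-3$, this is at
least $3$, so $\g_v$ is semisimple. Otherwise, a suitable choice of $p+q-2$ standard
basis vectors gives a minimal vector with $\g_v=\mathfrak{so}(1,1)$.

(3) and (4) Every vector annihilated by $\fa$ is minimal, because the weight spaces of
$\fa$ are orthogonal. For $SL_2(\R)$, we have $\zz(v)\neq0$ exactly when $\g_v$ is
conjugate to $\fa$. So (c) fails if and only if $V^{\fa}\neq V^G$, which gives (3). A
non-zero element of $\fa\subset\g\simeq\g^*$ lies in its own split centre, which gives
(4).\qed

\appendix
\section{Representations of index one}\label{app:index}

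In this appendix we prove Lemma \ref{lem:alternative}. Let $v$ be a minimal vector with
$\zz\neq0$, for which (i) and (ii) fail. We will find another one which satisfies
(iii).

Fix $0\neq Z\in\zz$, and a simple ideal $\fs$ of $\g_\CC$ in which $Z$ has a non-zero
component $Z_\fs$. The projection onto $\fs$ lies in the complexified centroid. So
$Z_\fs$ belongs to $\hh_\CC$, and it acts trivially on $\hh_\CC$ and on $N_\CC$. As
$V\simeq\g/\hh\oplus N$, and $\ad Z$ has real eigenvalues,
\[\tr_{V_\CC}(Z_\fs^2)=B(Z_\fs,Z_\fs)>0.\]
Hence the trace form of $V_\CC$ equals the Killing form on $\fs$; one says that
$V_\CC$ has \textbf{index one}. Moreover, $Z_\fs\in\fs_w$ for all $w\in v+N$, and
$G(v+N)$ is Zariski dense in $V_\CC$. So $\fs_w\neq0$ for generic $w\in V_\CC$.

\begin{lemma}[cf.\ \cite{AVE}]
For generic $w$, $\fs_w$ is the Lie algebra of a torus.
\end{lemma}

\begin{proof}
Otherwise, $\fs_w$ generically contains a non-zero nilpotent element. There are
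finitely many nilpotent orbits. So for some nilpotent $E\neq0$, the orbits which meet
$\ker E$ fill a dense set, and $\fs w+\ker E=V_\CC$ for some $w\in\ker E$. Then
$X\mapsto Xw$ maps $(\ad E)^k\fs$ onto $E^kV_\CC$ for all $k\geq1$. For $k=1$, it has
$E$ in its kernel. Let $E_0$ be the semisimple element of an $\mathfrak{sl}_2$-triple
containing $E$. In any representation,
$\tr(E_0^2)=\sum_{k\geq1}2k\operatorname{rank}(E^k)$. Thus
$\tr_{V_\CC}(E_0^2)<B(E_0,E_0)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:delta}
There is a non-zero $G$-invariant polynomial $\Delta$ on $V_\CC$ such that $G_w$ fixes
$Z_\fs$ for all $w\in v+N$ with $\Delta(w)\neq0$.
\end{lemma}

\begin{proof}
Assume first that the generic $\fs_w$ is a line. The polynomial maps $F:V_\CC\to\fs$
with $F(w)w=0$ form a reflexive module of rank one over a polynomial ring. So this
module has a generator $F$, unique up to a scalar. As $G$ has no non-trivial
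characters, $F$ is $G$-equivariant. The invariant $\Delta:=B(F,F)$ is non-zero, because
$B$ is non-degenerate on Lie algebras of tori. For generic $w\in v+N$, hence for all,
we have $F(w)\in\CC Z_\fs$. Since $G_w$ fixes $F(w)$, the claim follows.

Assume now that the generic $\fs_w$ has dimension at least two. Let $V_1$ be the sum of
the non-trivial irreducible $\fs$-summands of $V_\CC$. We use Elashvili's
classification \cite{Ela}; the cases with toral generic stabilizer are collected in
\cite[Appendix A]{PY}. Up to automorphisms of $\fs$, those of dimension at least two
are among the following:
\begin{enumerate}[(1)]
\item $V_1$ is the adjoint representation;
\item $\fs=\mathfrak{sl}_n$, and $V_1$ is the sum of $S^2\CC^n$ and of $\wedge^2\CC^n$
or its dual;
\item $\fs=\mathfrak{sl}_8$, and $V_1$ is the sum of $\wedge^3\CC^8$ and of $\CC^8$ or
its dual;
\item $\fs=\mathfrak{sl}_6$, and $V_1=\wedge^3\CC^6\otimes\CC^2$.
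\end{enumerate}
By Schur's lemma, the other simple ideals act trivially on $V_1$ in cases (1)--(3), and
through $\mathfrak{sl}_2$ in case (4). Let $S$ be the simply connected group of $\fs$
in cases (1)--(3), and let $S=SL_6\times SL_2$ in case (4). We claim that the
stabilizer in $S$ of a generic $w\in V_1$ centralizes $\fs_w$.

In cases (1) and (2), this stabilizer is a maximal torus of $S$, respectively of
$SO_n$. In case (3), a generic three-vector is a Cartan form of
$\mathfrak{sl}_3\simeq\CC^8$. It is fixed only by maps $\zeta\gamma$, with $\zeta^3=1$
and $\gamma$ an automorphism of $\mathfrak{sl}_3$. If $\zeta\gamma$ also fixes a
generic vector or covector, then $\zeta=1$, because $\gamma$ preserves the Killing
form. Then $\gamma$ is the identity on the corresponding Cartan subalgebra, which is
$\fs_w$. In case (4), $V_1$ is the isotropy representation of the quasi-split symmetric
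pair $(\mathfrak e_6,\mathfrak{sl}_6\oplus\mathfrak{sl}_2)$. A generic $w$ is regular
semisimple in $\mathfrak e_6$, so its centralizer in $E_6$ is a torus. This proves the
claim.

In all four cases the generic stabilizer is reductive, so the generic $S$-orbit is
closed, by Popov's criterion \cite{Pop}. Hence some non-zero $S$-invariant polynomial
on $V_1$ vanishes on the non-generic vectors. Let $\Delta$ be its pull-back to $V_\CC$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alternative}]
The polynomial $n\mapsto\Delta(v+n)$ on $N$ is non-zero and $H$-invariant. By (F1), it
is non-zero at some minimal vector $n$. Choose a small $t>0$ such that $w:=v+tn$
satisfies $\Delta(w)\neq0$. By Lemma \ref{lem:git}(c), the orbit of $w$ is closed and
$G_w\subset H$. As $Z$ acts trivially on $N$, we have $Z\in\zz(w)$. By Lemma
\ref{lem:delta}, the form $\lambda:=\operatorname{Re}B(Z_\fs,\cdot)$ is
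$G_w$-invariant, and $\lambda(Z)=B(Z_\fs,Z_\fs)>0$. So (iii) holds for a minimal vector
in the orbit of $w$.
\end{proof}

\begin{thebibliography}{AVE67}

\bibitem[AVE67]{AVE} E.~M. Andreev, \`E.~B. Vinberg and A.~G. Elashvili. Orbits of
greatest dimension in semi-simple linear Lie groups. \emph{Funct. Anal. Appl.},
1:257--261, 1967.

\bibitem[Boc45]{Boc} S.~Bochner. Compact groups of differentiable transformations.
\emph{Ann. of Math.}, 46:372--381, 1945.

\bibitem[CG97]{CG} G.~Cairns and \'E.~Ghys. The local linearization problem for smooth
$SL(n)$-actions. \emph{Enseign. Math.}, 43:133--171, 1997.

\bibitem[Con85]{Conn} J.~F. Conn. Normal forms for smooth Poisson structures.
\emph{Ann. of Math.}, 121:565--593, 1985.

\bibitem[Ela72]{Ela} A.~G. Elashvili. Canonical form and stationary subalgebras of
points of general position for simple linear Lie groups. \emph{Funct. Anal. Appl.},
6:44--53, 1972.

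\bibitem[FM04]{FM} R.~L. Fernandes and P.~Monnier. Linearization of Poisson brackets.
\emph{Lett. Math. Phys.}, 69:89--114, 2004.

\bibitem[FiM22]{FiM} D.~Fisher and K.~Melnick. Smooth and analytic actions of
$SL(n,\R)$ and $SL(n,\mathbb Z)$ on closed $n$-dimensional manifolds.
arXiv:2210.09516.

\bibitem[GS68]{GS} V.~Guillemin and S.~Sternberg. Remarks on a paper of Hermann.
\emph{Trans. Amer. Math. Soc.}, 130:110--116, 1968.

\bibitem[Her68]{Her} R.~Hermann. The formal linearization of a semisimple Lie algebra
of vector fields about a singular point. \emph{Trans. Amer. Math. Soc.},
130:105--109, 1968.

\bibitem[Kir85]{Kir} F.~C. Kirwan. Partial desingularisations of quotients of
nonsingular varieties and their Betti numbers. \emph{Ann. of Math.}, 122:41--85, 1985.

\bibitem[Kus67]{Kus} A.~G. Kushnirenko. Linear-equivalent action of a semisimple Lie
group in the neighborhood of a stationary point. \emph{Funct. Anal. Appl.},
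1:89--90, 1967.

\bibitem[Lun75]{Luna} D.~Luna. Sur certaines op\'erations diff\'erentiables des groupes
de Lie. \emph{Amer. J. Math.}, 97:172--181, 1975.

\bibitem[MZ22a]{MZ1} I.~M\u{a}rcu\c{t} and F.~Zeiser. The Poisson linearization problem
for $\mathfrak{sl}_2(\CC)$. Part I: Poisson cohomology. arXiv:2212.07512.

\bibitem[MZ22b]{MZ2} I.~M\u{a}rcu\c{t} and F.~Zeiser. The Poisson linearization problem
for $\mathfrak{sl}_2(\CC)$. Part II: The Nash-Moser method. arXiv preprint, 2022.

\bibitem[Nes84]{Ness} L.~Ness. A stratification of the null cone via the moment map.
\emph{Amer. J. Math.}, 106:1281--1329, 1984.

\bibitem[PY17]{PY} D.~Panyushev and O.~Yakimova. Semi-direct products of Lie algebras
and covariants. arXiv:1705.02631.

\bibitem[Pop70]{Pop} V.~L. Popov. Stability criteria for the action of a semisimple
group on a factorial manifold. \emph{Math. USSR-Izv.}, 4:527--535, 1970.

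\bibitem[RS90]{RS} R.~W. Richardson and P.~J. Slodowy. Minimum vectors for real
reductive algebraic groups. \emph{J. London Math. Soc.}, 42:409--429, 1990.

\bibitem[Son25]{Son} M.~Son. Real analytic $\mathrm{SL}(n,\R)$-actions on closed
manifolds. arXiv:2508.04499.

\bibitem[Ste57]{Ste} S.~Sternberg. Local contractions and a theorem of Poincar\'e.
\emph{Amer. J. Math.}, 79:809--824, 1957.

\bibitem[Sto80]{Sto} D.~Stowe. The stationary set of a group action. \emph{Proc. Amer.
Math. Soc.}, 79:139--146, 1980.

\bibitem[Wei83]{Wei} A.~Weinstein. The local structure of Poisson manifolds.
\emph{J. Differential Geom.}, 18:523--557, 1983.

\end{thebibliography}

\end{document}
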